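\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Limits of split bundles on $\PP^4$]{Limits of split bundles on $\PP^4$ and of complete intersection surfaces in positive and mixed characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a family of rank two vector bundles on $\PP^4$ in characteristic $p$ whose general member is a sum of line bundles and whose special member is indecomposable. Such families were known on $\PP^3$ for all $p$, and on $\PP^4$ for $p=2$. The construction also works over every sufficiently ramified discrete valuation ring of mixed characteristic. As a consequence, for every $p$ there are smooth complete intersection surfaces in $\PP^4$, both in characteristic $p$ and in characteristic zero, which specialize to smooth surfaces in characteristic $p$ that are not complete intersections in any embedding. The bundles come from a complete three dimensional family of subgroup schemes of order $p^3$ of $\mathbb{G}_a^2$.
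\end{abstract}

\maketitle

\section{Introduction}

The simplest subvarieties of projective space are the complete intersections, and the simplest vector bundles on it are the split ones, that is, the direct sums of line bundles. To understand their place in a moduli space one has to know what they can degenerate to. In codimension two the questions for subvarieties and for bundles are tied together by the Serre correspondence.

On $\PP^1$ every bundle splits. On $\PP^2$ a split bundle of rank two can degenerate to an indecomposable one~\cite{St83}. In higher dimension the following problem, which for space curves goes back to Peskine (see~\cite{EH99},~\cite{KPR03a}), is much harder.

\begin{problem}\label{problem}
Let $n\geq 3$. If the general member of a family of rank two bundles on $\PP^n$ splits, does the special member split? If the general member of a smooth family of codimension two subvarieties of $\PP^n$ is a complete intersection, is the special member one too?
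\end{problem}

In characteristic zero the problem is open for every $n\geq 3$. Mohan Kumar~\cite{Ku91} showed that the answer is negative for $n=3$ in positive characteristic. For $n\geq 4$, indecomposable rank two bundles of any kind are hard to find, and for large $n$ they are conjectured not to exist~\cite{Ha74}. Such bundles were constructed on $\PP^4$ in every positive characteristic in~\cite{Ku97} and~\cite{KPR02}. The closest earlier work on Problem~\ref{problem} is that of Mohan Kumar, Peterson and Rao~\cite{KPR03a}. They obtain indecomposable limits of split rank two bundles on $\PP^3$ in every characteristic $p>0$, and on $\PP^4$ in characteristic $2$.

This paper settles the case $n=4$ in every positive characteristic. It also allows the general fiber to have characteristic zero. For a prime $p$ put
\begin{equation}\label{eq-m}
m=p^4\left((p^3-1)(p^4-p-1)-(p+1)^2\right).
\end{equation}
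This is a positive integer.

\begin{theorem}\label{main}
Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $k$ of characteristic $p>0$. If $K$ has characteristic zero, assume that the absolute ramification index of $R$ is at least $2p^3$. Then the following hold.
\begin{enumerate}
\item There is a rank two vector bundle $\EE$ on $\PP^4_R$ such that $\EE_K\cong\OO\oplus\OO(m)$ and $\EE_{\bar k}$ is indecomposable.
\item Suppose that $k$ is infinite. For all sufficiently large $n$ there is a closed subscheme $\mathcal{X}\subset\PP^4_R$, smooth over $R$, such that $\mathcal{X}_K$ is a complete intersection surface of type $(n,n+m)$ and $\mathcal{X}_{\bar k}$ is not isomorphic to a complete intersection in any projective space.
\end{enumerate}
\end{theorem}

Taking $R=k[[t]]$ and $R=W(k)[t]/(t^{2p^3}-p)$ gives the two parts of the next statement.

\begin{corollary}\label{main-cor}
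Let $k$ be an algebraically closed field of characteristic $p>0$, and let $n$ be sufficiently large.
\begin{enumerate}
\item The complete intersections of type $(n,n+m)$ do not form a closed subset of the Hilbert scheme of smooth surfaces in $\PP^4_k$.
\item There is a smooth surface in $\PP^4_k$ which is not a complete intersection in any embedding, but which lifts to a complete intersection of type $(n,n+m)$ in characteristic zero.
\end{enumerate}
\end{corollary}

Theorem~\ref{main} has some limitations. It says nothing about residue characteristic zero, nor about $\PP^n$ for $n\geq 5$. No attempt has been made to minimize $m$ or the ramification bound, but the method gives neither $m=0$ nor an unramified ring. So the following is left open.

\begin{problem}
For odd $p$, does the trivial rank two bundle on $\PP^4$ have an indecomposable limit in characteristic $p$? Is there a rank two bundle on $\PP^4_{W(k)}$ with split generic fiber and indecomposable special fiber?
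\end{problem}

The proof is organized as follows. Section~\ref{sec-prelim} collects the standard facts that are needed.

In Section~\ref{sec-groups} we write down a finite flat subgroup scheme of $\mathbb{G}_a^2$ of order $p^3$ over the punctured hypersurface $w^{p+1}=a^pd+b^pc$, together with two local equations for it on each of four charts.

In Section~\ref{sec-bundles} this family is transported to $\PP^4_R$. One coordinate of $\mathbb{G}_a^2$ becomes the uniformizer of $R$, and the other becomes a $p^4$-th root of the equation of the hypersurface. The outcome is a subcanonical local complete intersection of codimension two which is supported in the special fiber. Its Serre bundle proves Theorem~\ref{main}(1).

In Section~\ref{sec-surfaces} we take zero schemes of sections and prove Theorem~\ref{main}(2). Section~\ref{sec-examples} contains examples.

Finally we explain where the characteristic enters. A flat limit of zero dimensional complete intersections in the plane is usually not a complete intersection. A flat limit of finite subgroup schemes of $\mathbb{G}_a^2$ is again a subgroup scheme, so it is a fiber of the map to a smooth quotient surface and is still defined by two equations. Nontrivial finite subgroup schemes exist only in positive characteristic. Their simplest complete family is the pencil of subgroups $\alpha_p\subset\alpha_p^2$ used by Moret-Bailly~\cite{MB81}. The characteristic enters again when the Frobenius is used to pass from a hypersurface to a thickening of it. This device, in the construction of low rank bundles, is taken from~\cite{Ku97} and~\cite{KPR02}. The idea of obtaining bundles from multiple structures goes back to Ferrand~\cite{Fe75}; see also~\cite{Va02}.

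\section{Preliminaries.}\label{sec-prelim}

For a coherent sheaf $\mathcal{F}$ on a projective scheme we write $H^i_*(\mathcal{F})=\bigoplus_{j\in\mathbb{Z}}H^i(\mathcal{F}(j))$. By Horrocks' criterion~\cite{Ho64}, a vector bundle $E$ on $\PP^n$ over a field splits if and only if $H^i_*(E)=0$ for $0<i<n$.

We use the Serre correspondence (\cite{Se60},~\cite{Ha78}) in the following form.

\begin{lemma}\label{serre}
Let $P$ be a Noetherian scheme and $Z\subset P$ a closed subscheme whose ideal $\II$ is generated at every point of $Z$ by a regular sequence of length two. Let $L$ be a line bundle on $P$ such that $\wedge^2(\II/\II^2)\cong L|_Z$ and $H^2(P,L)=0$. Then there is an exact sequence
\[
0\rightarrow L\stackrel{\tau}{\rightarrow}\EE\rightarrow\II\rightarrow 0
\]
with $\EE$ locally free of rank two, and $\tau$ vanishes exactly at the points of $Z$.
\end{lemma}

\begin{proof}
The Koszul resolution gives $\mathcal{H}om(\II,L)=L$ and
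\[
\mathcal{E}xt^1(\II,L)\cong\mathcal{H}om(\wedge^2(\II/\II^2),L|_Z)\cong\OO_Z.
\]
The local to global spectral sequence gives an exact sequence
\[
\mathrm{Ext}^1(\II,L)\rightarrow H^0(\mathcal{E}xt^1(\II,L))\rightarrow H^2(P,L)=0.
\]
Hence some extension has a class which generates $\mathcal{E}xt^1(\II,L)$ everywhere. Near a point of $Z$ this extension is, up to a unit, the Koszul resolution of $\II$. Away from $Z$ it is an extension of line bundles. Both assertions follow.
\end{proof}

\begin{lemma}\label{hartogs}
Let $Z$ be a Noetherian Cohen--Macaulay scheme. A line bundle on $Z$ which is trivial outside a closed subset of codimension at least two is trivial.
\end{lemma}

\begin{proof}
The depth of $Z$ along the closed subset is at least two. So a trivializing section and its inverse both extend to $Z$, and the product of the extensions is $1$.
\end{proof}

The next result is a special case of the splitting criterion of~\cite{KPR03b}. We recall the argument to make clear that it is valid in every characteristic.

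\begin{proposition}\label{H2}
A rank two bundle $E$ on $\PP^4$ over a field with $H^2_*(E)=0$ splits.
\end{proposition}

\begin{proof}
Generators of $M=H^1_*(E)$ define an extension $0\to E\to E'\to C\to 0$ with $C$ split and $H^1_*(E')=H^2_*(E')=0$. The same construction for the dual of $E'$ gives $0\to A\to B\to E'\to 0$ with $A$ split and $H^i_*(B)=0$ for $i=1,2,3$. So $B$ splits. Let $N$ be the kernel of $B\to C$. There is an exact sequence $0\to A\to N\to E\to 0$, and $M=H^1_*(N)$ is the cokernel of $H^0_*(B)\to H^0_*(C)$.

The bundle $\wedge^2N$ has a filtration with quotients $\wedge^2A$, $A\otimes E$ and $\wedge^2E$. Hence $H^2_*(\wedge^2N)=0$. On the other hand, the exact sequence
\[
0\to\wedge^2N\to\wedge^2B\to B\otimes C\to \mathrm{Sym}^2C\to 0
\]
identifies $H^2_*(\wedge^2N)$ with the cokernel of $H^0_*(B\otimes C)\to H^0_*(\mathrm{Sym}^2C)$, which is the module $\mathrm{Sym}^2M$. Thus $M=0$ by Nakayama's lemma. Since $E^{\vee}$ is a twist of $E$, Serre duality gives $H^3_*(E)=0$, and $E$ splits.
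\end{proof}

\begin{lemma}\label{bertini}
Let $E$ be a rank two bundle on $\PP^r$, $r\geq 2$, over an infinite field. If $E(-1)$ is globally generated, then a general section of $E$ is transverse to the zero section.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. For every closed point $x$ the map $H^0(E)\to E\otimes\OO/\mathfrak{m}_x^2$ is surjective. So the sections which vanish at $x$ and whose differential at $x$ has rank at most one have codimension $2+(r-1)$. This is larger than $r$.
\end{proof}

Lastly we need a theorem of Deligne.

\begin{theorem}[{\cite[Th\'eor\`eme 1.8]{De73}}]\label{deligne}
Let $Y\subset\PP^N$ be a smooth complete intersection surface over an algebraically closed field of any characteristic. Then the quotient of $\Pic(Y)$ by the subgroup generated by $\OO_Y(1)$ is torsion free.
\end{theorem}

\section{A family of infinitesimal subgroup schemes of the plane.}\label{sec-groups}

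Fix a prime $p$. In the ring $\mathbb{Z}[a,b,c,d,w,s,t]$ put $\ell=as-bt$ and
\begin{equation}\label{eq-polys}
\begin{aligned}
f&=w^{p+1}-a^pd-b^pc,\\
F&=a^{p^2+p}\ell-a^{p^2}wt^p-ct^{p^2},\\
G&=b^{p^2+p}\ell-b^{p^2}ws^p+ds^{p^2},\\
H&=w^p\ell-cs^p-dt^p.
\end{aligned}
\end{equation}
Let $A=\mathbb{F}_p[a,b,c,d,w]/(f)$. It is a domain, because $f$ is linear in $d$ with coprime coefficients. Consider the ideal
\[
J=(F,\,G,\,H,\,s^{p^3},\,t^{p^3})\subset A[s,t].
\]
This section shows that, away from the origin of $\Spec A$, two of these five generators always suffice.

\begin{proposition}\label{charts}
Put
\[
J_a=(F,t^{p^3}),\qquad J_b=(G,s^{p^3}),\qquad J_c=(F,H),\qquad J_d=(G,H).
\]
\begin{enumerate}
\item For each $u\in\{a,b,c,d\}$, the ideals $J$ and $J_u$ become equal in $A[u^{-1}][s,t]$, and the quotient ring is free of rank $p^3$ over $A[u^{-1}]$.
\item In $A[s,t]$ we have
\begin{equation}\label{eq-key}
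c^{p+1}t^{p^3}+a^{p^3+p^2+p}H=a^{p^3}w^pF-cF^p.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa$ be the fraction field of $A$. We first show that $J\kappa[s,t]=(F,t^{p^3})$. Modulo $(F,t^{p^3})$ we have
\[
\ell\equiv\frac{w}{a^p}\,t^p+\frac{c}{a^{p^2+p}}\,t^{p^2}.
\]
Since $s=(bt+\ell)/a$, it follows that
\[
s^p\equiv\frac{b^p}{a^p}\,t^p+\frac{w^p}{a^{p^2+p}}\,t^{p^2},\qquad
s^{p^2}\equiv\frac{b^{p^2}}{a^{p^2}}\,t^{p^2},\qquad s^{p^3}\equiv 0.
\]
Substitute these expressions in $G$ and $H$. The terms in $t^p$ cancel in $G$, and the terms in $t^{p^2}$ cancel in $H$. What remains is
\[
G\equiv\frac{b^{p^2}}{a^{p^2+p}}\,(b^pc-w^{p+1}+a^pd)\,t^{p^2}=0,\qquad
H\equiv\frac{w^{p+1}-b^pc-a^pd}{a^p}\,t^p=0.
\]
So $J\kappa[s,t]=(F,t^{p^3})$, and $\kappa[s,t]/J\kappa[s,t]\cong\kappa[t]/(t^{p^3})$ has dimension $p^3$.

Next we check that $A[u^{-1}][s,t]/J_u$ is generated by $p^3$ elements as an $A[u^{-1}]$-module. For $u=a$, the equation $F=0$ expresses $s$ as a polynomial in $t$, so the $t^j$ with $j<p^3$ generate. For $u=b$, the equation $G=0$ expresses $t$ as a polynomial in $s$ in the same way. For $u=c$, give $s$ weight $2$ and $t$ weight $1$. The terms of highest weight of $H$ and $F$ are then $-cs^p$ and $-ct^{p^2}$. By induction on the weight, the monomials $s^it^j$ with $i<p$ and $j<p^2$ generate. For $u=d$, exchange the two weights. The highest terms of $H$ and $G$ become $-dt^p$ and $ds^{p^2}$, and the same argument applies.

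We obtain surjections
\[
A[u^{-1}]^{\oplus p^3}\rightarrow A[u^{-1}][s,t]/J_u\rightarrow A[u^{-1}][s,t]/J.
\]
By the first paragraph their composite becomes an isomorphism over $\kappa$. Its source is torsion free, so it is injective. Hence both maps are isomorphisms, and (1) is proved.

For (2), we have $F^p=a^{p^3+p^2}\ell^p-a^{p^3}w^pt^{p^2}-c^pt^{p^3}$. Therefore
\[
a^{p^3}w^pF-cF^p=a^{p^3+p^2}\left(a^pw^p\ell-w^{p+1}t^p-c\ell^p\right)+c^{p+1}t^{p^3}.
\]
Since $\ell^p=a^ps^p-b^pt^p$ and $w^{p+1}-b^pc=a^pd$, the expression in parentheses equals $a^pH$.
\end{proof}

\begin{remarks}
The following comments explain the formulas and are not needed later.
\begin{enumerate}
\item The generators of $J$ are additive polynomials in $s$ and $t$. So over the complement of the origin in $\Spec A$ they define a finite flat subgroup scheme $\Gamma\subset\mathbb{G}_a^2$ of order $p^3$. Its geometric fibers are isomorphic to $\alpha_{p^3}$ where $(a,b)\neq(0,0)$, and to $\alpha_p\times\alpha_{p^2}$ elsewhere. For each of them, the quotient map of the plane is a composite of three quotients by nowhere vanishing vector fields $D$ with $D^p=0$.
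\item Where $a\neq 0$, $\Gamma$ is the graph of $s=\beta_0t+\beta_1t^p+\beta_2t^{p^2}$ over $t^{p^3}=0$, with $\beta_0=b/a$, $\beta_1=w/a^{p+1}$ and $\beta_2=c/a^{p^2+p+1}$. The equation $f=0$ is what appears when this additive polynomial is inverted to express $t$ in terms of $s$.
\end{enumerate}
\end{remarks}

\section{Indecomposable limits of split bundles on $\PP^4$.}\label{sec-bundles}

Theorem~\ref{main}(1) is the case of the next result in which $R$ is a discrete valuation ring and $t$ is a uniformizer.

\begin{theorem}\label{bundles}
Let $p$ be a prime and let $m$ be as in~\eqref{eq-m}. Let $R$ be a one dimensional Noetherian domain, and $t\in R$ a nonzero nonunit such that $p\in t^{2p^3}R$. Then there is a rank two vector bundle $\EE$ on $\PP^4_R$ with the following properties.
\begin{enumerate}
\item The restriction of $\EE$ to $\PP^4_{R[1/t]}$ is isomorphic to $\OO\oplus\OO(m)$.
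\item For every homomorphism from $R/tR$ to a field $k$, the bundle $\EE_k$ on $\PP^4_k$ is indecomposable.
\end{enumerate}
\end{theorem}

If $R$ has characteristic $p$, the hypothesis on $p$ is automatic. In particular we get the following.

\begin{corollary}
Over every field of positive characteristic there is a rank two bundle on $\PP^4\times\mathbb{A}^1$ which is split over $\mathbb{A}^1\setminus\{0\}$ and whose fiber over $0$ is geometrically indecomposable.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{bundles}]
Let $S=R[x_0,\dots,x_4]$ with its standard grading. The scheme $\PP^4_R$ is Cohen--Macaulay, since $R$ is. The proof has five steps.

\medskip
\textbf{Step 1.} Definition of a subscheme $Z\subset\PP^4_R$.

Put $Q=p^4$, $\alpha=Q-p-1$ and $\sigma=(p+1)^2$. Give $t$ weight $0$, $s$ weight $\sigma$, and $a,b,c,d,w$ the respective weights
\begin{gather*}
n_0=\alpha,\qquad n_1=\alpha+\sigma,\qquad n_2=(p^2+p+1)\alpha+\sigma,\\
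n_3=(p^2+p+1)\alpha+(p+1)\sigma,\qquad n_4=(p+1)\alpha+\sigma.
\end{gather*}
Then $\ell$, $F$, $G$ and $H$ are homogeneous, of weights $n_1$, $n_2$, $(p^2+p+1)n_1$ and $n_3$. The polynomial $f$ is homogeneous of weight
\[
(p+1)^2\alpha+(p+1)\sigma=\sigma(\alpha+p+1)=Q\sigma.
\]
Hence
\[
g=f(x_0^{n_0},\dots,x_4^{n_4})=x_4^{(p+1)n_4}-x_0^{pn_0}x_3^{n_3}-x_1^{pn_1}x_2^{n_2}
\]
is a form of degree $Q\sigma$. Define $\varphi\colon\mathbb{Z}[a,b,c,d,w,s,t]\to S$ by
\[
(a,b,c,d,w)\mapsto(x_0^{Qn_0},\dots,x_4^{Qn_4}),\qquad s\mapsto g,\qquad t\mapsto t.
\]
It sends homogeneous polynomials of weight $j$ to forms of degree $Qj$. So
\[
I=\left(\varphi(F),\,\varphi(G),\,\varphi(H),\,g^{p^3},\,t^{p^3}\right)\subset S
\]
is a homogeneous ideal. Let $Z\subset\PP^4_R$ be the subscheme that it defines, and $\II$ its ideal sheaf.

Since $F,G,H\in(s,t)$, the support of $Z$ is $\{t=g=0\}$. The form $g$ is monic in $x_4$. Hence this support is a hypersurface in each of the finitely many fibers over $\Spec R/tR$, and it is covered by the open sets $x_i\neq 0$ for $0\leq i\leq 3$. In particular $Z$ has pure dimension three and pure codimension two.

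\medskip
\textbf{Step 2.} $Z$ is a local complete intersection.

By hypothesis $p\in t^{2p^3}R\subset I^2$. Since $f$ has integer coefficients and $Q$ is a power of $p$,
\[
\varphi(f)\equiv g^Q \pmod p.
\]
As $Q\geq 2p^3$, this shows that $\varphi(f)\in I^2$. Therefore $\varphi$ induces a ring homomorphism
\[
\bar\varphi\colon A[s,t]\rightarrow S/I^2,
\]
and $\bar\varphi(J)$ generates the ideal $I/I^2$. From now on we omit $\varphi$ from the notation.

By Proposition~\ref{charts}(1), for $u\in\{a,b,c,d\}$ the two generators of $J_u$ generate $I/I^2$ after $u$ is inverted. By Nakayama's lemma, their dehomogenizations generate $\II$ at every point of $Z_u=Z\cap\{u\neq 0\}$. These four open sets cover $Z$. Since $Z$ has codimension two in a Cohen--Macaulay scheme, the two generators form a regular sequence. In particular they give a basis of $\II/\II^2$ over $Z_u$.

\medskip
\textbf{Step 3.} $\wedge^2(\II/\II^2)\cong\OO_Z(m)$.

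Apply $\bar\varphi$ to~\eqref{eq-key}. Since $F^p\in I^2$, we get
\[
c^{p+1}t^{p^3}+a^{p^3+p^2+p}H=a^{p^3}w^pF\qquad\text{in } I/I^2.
\]
Taking the exterior product with $F$ shows that, on $Z_a\cap Z_c$,
\begin{equation}\label{eq-glue}
\frac{F\wedge t^{p^3}}{a^{p^3+p^2+p}}=-\frac{F\wedge H}{c^{p+1}}.
\end{equation}
Both sides are homogeneous of degree
\[
Q\left(n_2-(p^3+p^2+p)n_0\right)=Q(n_3-pn_2)=Q\left(\sigma-(p^3-1)\alpha\right)=-m.
\]
By Step 2, the left side of~\eqref{eq-glue} is a nowhere vanishing section of the line bundle $\wedge^2(\II/\II^2)\otimes\OO_Z(-m)$ on $Z_a$, and the right side is one on $Z_c$. So this line bundle is trivial on $Z_a\cup Z_c$.

On the complement we have $t=x_0=x_2=0$, and then $g=0$ forces $x_4=0$. Thus the complement is a finite union of lines, and it has codimension two in $Z$. By Step 2, $Z$ is Cohen--Macaulay. The assertion now follows from Lemma~\ref{hartogs}.

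\medskip
\textbf{Step 4.} The bundle, and the proof of (1).

Since $H^2(\PP^4_R,\OO(m))=0$, Lemma~\ref{serre} gives a rank two bundle $\EE$ and an exact sequence
\[
0\rightarrow\OO(m)\stackrel{\tau}{\rightarrow}\EE\rightarrow\II\rightarrow 0,
\]
where $\tau$ vanishes exactly at the points of $Z$. Over $R[1/t]$ the scheme $Z$ is empty. There $\EE$ is an extension of $\OO$ by $\OO(m)$, which splits because $H^1(\PP^4_{R[1/t]},\OO(m))=0$.

\medskip
\textbf{Step 5.} The proof of (2).

Suppose that $\EE_k\cong\OO(i)\oplus\OO(j)$. By flatness, $\EE_k$ has the same Hilbert polynomial as $\OO\oplus\OO(m)$. Comparing the coefficients in degrees three and two gives $i+j=m$ and $i^2+j^2=m^2$. Hence $\{i,j\}=\{0,m\}$. As $m>0$, it follows that
\begin{equation}\label{eq-vanish}
H^0(\EE_k(-m-e))=0\qquad\text{for all } e>0.
\end{equation}

On the other hand, $\tau$ restricts to a section $\tau_k$ of $\EE_k(-m)$ whose set of zeros is exactly the hypersurface $\{g=0\}\subset\PP^4_k$. So $\tau_k$ is nonzero, and it is divisible by an irreducible factor $h$ of $g$ over $k$. Then $\tau_k/h$ is a nonzero section of $\EE_k(-m-\deg h)$. This contradicts~\eqref{eq-vanish}.
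\end{proof}

\section{Smooth limits of complete intersection surfaces.}\label{sec-surfaces}

We now prove Theorem~\ref{main}(2), in a slightly more precise form.

\begin{theorem}\label{surfaces}
Let $R$, $K$ and $k$ be as in Theorem~\ref{main}, with $k$ infinite. For all sufficiently large $n$ there is a closed subscheme $\mathcal{X}\subset\PP^4_R$, smooth of relative dimension two over $R$ with geometrically connected fibers, such that the following hold for $X=\mathcal{X}_{\bar k}$.
\begin{enumerate}
\item $\mathcal{X}_K$ is a complete intersection of type $(n,n+m)$.
\item $\omega_X\cong\OO_X(2n+m-5)$ and $H^1_*(\OO_X)\neq 0$. In particular $X$ is not arithmetically Cohen--Macaulay.
\item $X$ is not isomorphic to a complete intersection in any projective space.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\EE$ be the bundle of Theorem~\ref{bundles}. Choose $n\geq 3$ so large that $H^1(\PP^4_R,\EE(n))=0$ and $\EE_k(n-1)$ is globally generated. By Lemma~\ref{bertini}, $\EE_k(n)$ has a section which is transverse to the zero section. By the vanishing of $H^1$ it lifts to a section of $\EE(n)$. Let $\mathcal{X}$ be the zero scheme of the lift.

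The Jacobian criterion shows that $\mathcal{X}$ is smooth of relative dimension two over $R$ at every point of its special fiber. Since $\mathcal{X}$ is proper over $R$, the same holds everywhere. The generic fiber is the zero scheme of a section of $\OO(n)\oplus\OO(n+m)$, which gives (1). It is nonempty and geometrically connected, hence so is the special fiber.

Write $E=\EE_{\bar k}$. The normal bundle of $X$ is $E(n)|_X$, and adjunction gives the formula for $\omega_X$. The Koszul complex of the section is
\[
0\rightarrow\OO(-2n-m)\rightarrow E(-n-m)\rightarrow\II_X\rightarrow 0.
\]
Therefore, for every $j$,
\[
H^1(\OO_X(j))\cong H^2(\II_X(j))\cong H^2(E(j-n-m)).
\]
Since $E$ is indecomposable, Proposition~\ref{H2} shows that this group is nonzero for some $j$. This proves (2).

Suppose that $X$ is isomorphic to a complete intersection $Y\subset\PP^N$, and let $L$ be the line bundle on $X$ corresponding to $\OO_Y(1)$. Then $\omega_X$ is a power of $L$. Since $2n+m-5>0$, the class of $\OO_X(1)$ is torsion in $\Pic(X)/\mathbb{Z}L$. By Theorem~\ref{deligne}, $\OO_X(1)$ is a power of $L$. But $H^1(X,L^j)=0$ for all $j\in\mathbb{Z}$, because $Y$ is a complete intersection surface. This contradicts (2), and (3) follows.
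\end{proof}

\section{Examples.}\label{sec-examples}

\begin{example}
The first characteristic not covered on $\PP^4$ by~\cite{KPR03a} is $p=3$. Here $Q=81$ and
\[
(n_0,\dots,n_4)=(77,\,93,\,1017,\,1065,\,324).
\]
The subscheme $Z\subset\PP^4\times\mathbb{A}^1$ is defined over $\mathbb{F}_3$ by $s^{27}$, $t^{27}$ and
\[
a^{12}\ell-a^9wt^3-ct^9,\qquad b^{12}\ell-b^9ws^3+ds^9,\qquad w^3\ell-cs^3-dt^3,
\]
where $a,b,c,d,w$ stand for the powers $x_i^{81n_i}$, $\ell=as-bt$, and
\[
s=x_4^{1296}-x_0^{231}x_3^{1065}-x_1^{279}x_2^{1017}.
\]
The resulting family degenerates $\OO\oplus\OO(160866)$ to an indecomposable bundle.
\end{example}

\begin{example}
Theorem~\ref{bundles} applies to the order $R=\mathbb{Z}[t]/(t^{2p^3}-p)$, in which $tR$ is a maximal ideal with residue field $\mathbb{F}_p$. It gives a rank two bundle on $\PP^4_R$ which splits over the number field and modulo every maximal ideal except $tR$. Its reduction modulo $tR$ is geometrically indecomposable.
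\end{example}

\begin{example}
Let $R$ be as in Theorem~\ref{surfaces}, and restrict $\EE$ to the hyperplane $\PP^3_R=\{x_0=0\}$. The form $g$ does not vanish identically on its special fiber. So Step 5 of the proof of Theorem~\ref{bundles} applies, now comparing the coefficients in degrees two and one, and shows that the geometric special fiber $E'$ of the restriction is indecomposable. By Horrocks' criterion and Serre duality, $H^1_*(E')\neq 0$.

The construction of Theorem~\ref{surfaces} then gives a smooth family of curves in $\PP^3_R$. Its generic fiber is a complete intersection. Its geometric special fiber $C$ is not, since $H^1_*(\II_C)$ is a shift of $H^1_*(E')$. Hence the phenomenon found in~\cite{Ku91} also occurs for reductions modulo $p$ of complete intersection curves in characteristic zero.
\end{example}

\end{document}
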